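# Gibbs measures of the six-vertex model beyond positive association

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the six-vertex model on $\mathbb Z^2$ with weights $a,b,c$ that are the sides of an acute triangle. For $a=b$ this is the whole range $0<\Delta<1$ of the anisotropy parameter, including the part $\frac12<\Delta<1$ where the FKG condition fails. We prove that every non-frozen value of the mean arrow flow belongs to exactly one ergodic Gibbs measure. This measure has a trivial tail and a rough height function, and the surface tension is strictly convex. The proof uses neither monotonicity nor exact solvability. It rests on exchanging two independent samples along the paths on which they disagree.

## 1. Introduction

### 1.1. Motivation

In the six-vertex model every edge of $\mathbb Z^2$ carries an arrow, and two arrows enter and two leave each vertex. The six local patterns receive weights $a,a,b,b,c,c$. The large-scale behaviour is expected to be governed by
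$$\Delta=\frac{a^2+b^2-c^2}{2ab}.$$
The arrows form a conserved flow, which is the rotated gradient of a height function. Bethe ansatz computations going back to Lieb [14] and Sutherland, Yang and Yang [21] predict a simple picture for $|\Delta|<1$. There should be one pure phase for each non-frozen mean flow, each such phase should be rough, and the surface tension should be strictly convex. See Reshetikhin [18] for a survey.

The rigorous methods for such statements rely on determinantal formulas, which require $\Delta=0$, or on the FKG lattice condition for the heights, which requires $c\ge\max\{a,b\}$. For $a=b=1$ this leaves out the entire interval $0<c<1$.

### 1.2. Main questions

We ask the following.

1. For which values of the flow does an ergodic Gibbs measure exist?
2. Does the flow determine this measure, and is the measure extremal?
3. Is the surface tension strictly convex?
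4. Is the height function rough?

Sheffield [20] answered (1)–(3) for square ice, $a=b=c$. The case $\Delta=0$ is covered by the theory of dimers [10, 20]. Lammers and Tassy [11] proved strict convexity for monotone Lipschitz models, which include $c\ge\max\{a,b\}$. At zero flow, logarithmic roughness is known in the monotone part of the disordered regime [5, 9]. To our knowledge, for $|\Delta|<1$ and $c<\max\{a,b\}$, questions (1)–(3) have remained open, and so has (4) at nonzero flow.

We answer all four questions when $a,b,c$ are the sides of an acute triangle. For $a=b$ this includes every weight for which the FKG condition fails. Obtuse triangles whose longest side is $a$ or $b$ are not covered.

Our starting point is the work of Biskup and Richthammer [2] on random permutations of one-dimensional point sets. They sort Gibbs measures by a conserved flow and reconnect cycles by swapping two jumps. They then prove uniqueness at a given flow by exchanging two independent samples between common cuts.

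We keep these three ingredients. In the plane we cannot count on common cuts, so we exchange the samples along their paths of disagreement. Swapping two jumps becomes re-pairing four edges at a vertex. Finite loops play the role of the stretches between cuts, and the work lies in the infinite paths.

If there are at least two infinite paths, they can be reconnected, and we deduce that they do not distinguish the two samples. The hard case is a single infinite path of positive density. In monotone models this case is excluded by a theorem that needs the FKG inequality [20]. We exclude it by using the independence of the two samples.

### 1.3. Further related work

Several of our tools come from elsewhere.

- The decomposition of two configurations into paths is an instance of McQuillan's windability [16]. For the six-vertex model, the relevant inequalities between $a^2,b^2,c^2$ appear in the work of Cai, Liu and Lu [3] on approximate counting. Crossing loops of weight two are also studied by Ryan [19].
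- Swapping infinite objects at a boundary cost is the basis of Sheffield's cluster swapping [20]. It is also the basis of the chain swapping of Chandgotia, Sheffield and Wolfram [4], who combine it with rewiring to prove strict concavity of the entropy for dimers on $\mathbb Z^3$.
- Lemma 2.7 is a version of the Lanford–Ruelle theorem [12]. Raoufi [17] plays a boundary cost against a volume gain in a related way for the Ising model.
- Section 5.3 follows the indistinguishability method of Lyons and Schramm [15].
- The switching identity in Section 6.2 is modelled on the path reversal of van Engelenburg and Lis [7].

For rigorous results on the free energy via the Bethe ansatz, see [6]. For $\Delta>1$ the picture is different: Aggarwal [1] showed that an open set of flows carries no ergodic Gibbs measure.

### 1.4. Outline

Section 2 sets up the model and states a chain of lemmas leading to the main result, Theorem 2.11. Sections 3 and 4 contain preparatory material. Section 5 treats several infinite paths. Section 6 treats a single infinite path and proves the theorem.

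## 2. Definitions and results

### 2.1. Arrow configurations and their flow

Write $\omega(e)=1$ if the arrow on $e$ points right or up, and $\omega(e)=-1$ otherwise. Let $\Omega$ be the set of configurations with two incoming arrows at each vertex. The four edges $N,E,S,W$ at a vertex can be split into two pairs in three ways:
$$\mathsf a=\{WS\mid EN\},\qquad \mathsf b=\{WN\mid ES\},\qquad \mathsf c=\{WE\mid NS\}.$$
The *type* of a vertex $v$ is the splitting into incoming and outgoing edges. Its weight $w_v(\omega)$ is $a$, $b$ or $c$ accordingly. We scale the weights so that $\min\{a,b,c\}=1$.

We label faces by their lower left corners. The *height function* $h$ of $\omega$ is defined up to a constant. It increases by $\omega(e)$ when we cross a vertical edge $e$ to the right, and by $-\omega(e)$ when we cross a horizontal edge $e$ upwards. Every function on faces with nearest-neighbour increments $\pm1$ arises in this way. We always take $h(x)\equiv x_1+x_2 \pmod 2$.

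Put $\Lambda_n=[-n,n]^2\cap\mathbb Z^2$, $\ell_s(x)=s_2x_1-s_1x_2$ and $\mathcal S=(-1,1)^2$. Shifts are denoted by $\tau_x$. Throughout, $\mathbb L=k\mathbb Z^2$ for some $k\ge1$.

**Lemma 2.1.** *Let $\mu$ be $\mathbb L$-invariant. For $\mu$-a.e. $\omega$, the averages of the horizontal and the vertical arrows over $\Lambda_n$ converge to a vector $s(\omega)\in[-1,1]^2$, and*
$$\max_{x\in\Lambda_n}\big|h(x)-h(0)-\ell_{s(\omega)}(x)\big|=o(n).$$

We call $s(\omega)$ the *flow*. It is a.s. constant if $\mu$ is $\mathbb L$-ergodic.

### 2.2. Specifications and Gibbs measures

A *box* $\Lambda$ is a rectangle of vertices. Its *inner* edges have both endpoints in $\Lambda$, and its *boundary* edges have exactly one. Its *rim* is the ring of faces adjacent to boundary edges. The boundary arrows determine the heights on the rim up to a constant.

The specification $\gamma_\Lambda(\cdot\mid\omega)$ resamples the inner edges with probabilities proportional to $w_\Lambda=\prod_{v\in\Lambda}w_v$. Its normalizing constant $Z_\Lambda(\omega)$ depends only on the boundary arrows. We write $Z_n=Z_{\Lambda_n}$. A probability measure $\mu$ on $\Omega$ is a *Gibbs measure* if $\mu\gamma_\Lambda=\mu$ for all boxes $\Lambda$.

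### 2.3. The condition on the weights, and swaps

We assume throughout that
$$q_{\mathsf a}=\frac{b^2+c^2-a^2}2>0,\qquad q_{\mathsf b}=\frac{a^2+c^2-b^2}2>0,\qquad q_{\mathsf c}=\frac{a^2+b^2-c^2}2>0. \tag{A}$$

Given $\omega,\omega'\in\Omega$, direct the edges on which they disagree according to $\omega$. Each vertex meets $0$, $2$ or $4$ such edges, half of them incoming.

**Definition 2.2.** A *triple* $\zeta=(\omega,\omega',\pi)$ consists of two configurations and, at each vertex $v$, a matching $\pi_v$ of the incoming with the outgoing disagreement edges. If $v$ meets four disagreement edges, then $\pi_v\in\{\mathsf a,\mathsf b,\mathsf c\}$ and we put $W_v(\zeta)=q_{\pi_v}$. Otherwise we put $W_v(\zeta)=w_v(\omega)w_v(\omega')$.

Following the matchings decomposes the disagreement edges into finite *loops* and doubly infinite *paths*, which may cross. A *strand* is a piece of a loop or path. To *swap* a strand is to exchange $\omega$ and $\omega'$ on it while keeping $\pi$.

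**Lemma 2.3.** *All $W_v$ are positive, and $\sum_{\pi_v}W_v=w_v(\omega)w_v(\omega')$. Swapping a strand preserves the ice rule and the value of $W_v$ at every vertex through which the strand passes.*

The *outside* of a box $\Lambda$ consists of the arrows on all edges that are not inner, together with the matchings at vertices not in $\Lambda$. Let $\hat\gamma_\Lambda$ be the kernel that keeps the outside and resamples the rest of a triple with probabilities proportional to $W_\Lambda=\prod_{v\in\Lambda}W_v$. Its normalizing constant is $Z_\Lambda(\omega)Z_\Lambda(\omega')$.

### 2.4. Free energy

A *boundary condition* on $\Lambda_n$ is a choice $\beta$ of boundary arrows with $Z_n(\beta)>0$. It is *$(s,\delta)$-flat* if $h-\ell_s$ oscillates by at most $\delta n$ on the rim. A sequence $(\beta_n)$ *has flow $s$* if $\beta_n$ is $(s,\delta_n)$-flat with $\delta_n\to0$. Such sequences exist: let $h(x)$ be the largest integer of the correct parity not exceeding $\ell_s(x)$.

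**Lemma 2.4.** *For each $s\in\mathcal S$ there is a number $S(s)$ such that $|\Lambda_n|^{-1}\log Z_n(\beta_n)\to S(s)$ for every sequence $(\beta_n)$ with flow $s$.*

The function $-S$ is the *surface tension*.

**Lemma 2.5.** *Let $(\beta_n)$ and $(\beta_n')$ have flows $s,s'\in[-1,1]^2$, and suppose that $\bar s=\frac12(s+s')\in\mathcal S$. Then*
$$\max_{\alpha+\alpha'=\beta_n+\beta_n'}Z_n(\alpha)Z_n(\alpha')\le \exp\big\{(2S(\bar s)+o(1))|\Lambda_n|\big\}.$$
*In particular, $S$ is concave.*

**Definition 2.6.** Two $\mathbb L$-ergodic Gibbs measures $\mu,\mu'$ with flows $s,s'$ form an *optimal pair* if $\bar s\in\mathcal S$ and, along some deterministic subsequence,
$$|\Lambda_n|^{-1}\log\big(Z_n(\omega)Z_n(\omega')\big)\to2S(\bar s)\qquad\mu\otimes\mu'\text{-a.s.}$$

By Lemmas 2.1 and 2.4, any two $\mathbb L$-ergodic Gibbs measures with the same flow in $\mathcal S$ form an optimal pair.

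### 2.5. Infinite paths

Fix an optimal pair. Sample $\omega\sim\mu$ and $\omega'\sim\mu'$ independently. Then choose the $\pi_v$ independently with probabilities proportional to $W_v$. This defines a random triple $\zeta$.

Let $\nu$ be the conditional law of $\omega$ given its tail $\sigma$-algebra. Define $\nu'$ likewise and put $\Xi=(\nu,\nu')$. Our aim is to compare $\nu$ with $\nu'$.

For $p\in[0,1]$, give the infinite paths independent labels $\xi\in\{0,1\}$ of mean $p$. Let $\zeta_p=(\omega_p,\omega_p',\pi)$ be obtained by swapping the paths with label $1$. The variable $\Xi$ always refers to the original $\omega,\omega'$. We write $\mathbb P$ and $\mathbb E$ for the joint law and its expectation.

**Lemma 2.7.** *Conditionally on $\Xi$, the law of $\zeta_p$ is preserved by every $\hat\gamma_\Lambda$.*

Each infinite path has an incoming and an outgoing *ray*. We identify rays that differ by finitely many edges. A *finite modification* of a triple is a triple that differs from it at finitely many edges and vertices. It has the same rays, although they may be joined differently.

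**Lemma 2.8.** *Let $0<p<1$. Almost surely, for every incoming ray and every outgoing ray of $\zeta_p$, there is a finite modification of $\zeta_p$ in which these two rays belong to the same path.*

These two lemmas dispose of every case but one.

**Lemma 2.9.** *Almost surely, either $\nu=\nu'$ or $\zeta$ has exactly one infinite path.*

The remaining case cannot carry all the probability.

**Lemma 2.10.** $\mathbb P(\nu=\nu')>0$.

### 2.6. Classification of Gibbs measures

**Theorem 2.11.** *Assume* (A) *and let $s\in(-1,1)^2$.*

(a) *There is exactly one $\mathbb Z^2$-ergodic Gibbs measure $\mu_s$ with flow $s$. For every $k$, it is also the only $k\mathbb Z^2$-ergodic Gibbs measure with flow $s$.*

(b) *The measure $\mu_s$ is trivial on the tail $\sigma$-algebra.*

(c) *If the boundary conditions of $\eta_N\in\Omega$ on $\Lambda_N$ have flow $s$, then $|\Lambda_N|^{-1}\sum_{x\in\Lambda_N}\tau_x\gamma_{\Lambda_N}(\cdot\mid\eta_N)$ converges weakly to $\mu_s$.*

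(d) *$\operatorname{Var}_{\mu_s}\big(h(x)-h(0)\big)\to\infty$ as $|x|\to\infty$.*

*Moreover, the surface tension $-S$ is strictly convex on $(-1,1)^2$.*

**Remark 2.12.** If an ergodic measure has $|s_1|=1$, then all horizontal arrows agree and each vertical line is uniformly directed. Such configurations have no other finite modifications, so every measure on them is Gibbs. The same holds if $|s_2|=1$. Together with these frozen measures, the theorem lists all periodic ergodic Gibbs measures.

**Remark 2.13.** Electric fields multiply $w_\Lambda$ by a function of the boundary arrows and so do not change the specifications. The classification therefore holds in arbitrary fields.

**Remark 2.14.** Condition (A) is needed for the positivity of the weights $W_v$. We do not know how to treat the remaining weights with $0<\Delta<1$. Part (d) gives no rate of growth.

## 3. Proofs: Preliminary observations

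### 3.1. Heights and triples

**Lemma 3.1.** *Let $g$ be an integer function on a finite set of faces, with $g(x)\equiv x_1+x_2\pmod 2$ and $|g(x)-g(y)|\le\|x-y\|_1$. Then $g$ extends to a height function.*

*Proof.* The function $x\mapsto\min_y\{g(y)+\|x-y\|_1\}$ extends $g$, is $1$-Lipschitz and has the correct parity. Its increments are therefore $\pm1$. ∎

Conversely, a height function on a rectangle of faces is $1$-Lipschitz for $\|\cdot\|_1$.

*Proof of Lemma 2.1.* By the multiparameter ergodic theorem, a.s. the arrow averages over $nQ$ converge for every square $Q$ with rational corners, and the limit $s(\omega)$ does not depend on $Q$. The interpolations of $x\mapsto n^{-1}(h(nx)-h(0))$ are uniformly Lipschitz. Their gradients converge weakly to that of $\ell_{s(\omega)}$, so they converge to $\ell_{s(\omega)}$ uniformly on compact sets. ∎

*Proof of Lemma 2.3.* If $v$ meets two disagreement edges, then $\pi_v$ is forced, and a swap exchanges the patterns of $\omega$ and $\omega'$ at $v$.

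If $v$ meets four, then $\omega'=-\omega$ there, and both configurations have the same type, say $\mathsf a$. The allowed matchings are $\mathsf b$ and $\mathsf c$, and $q_{\mathsf b}+q_{\mathsf c}=a^2$. A swap reverses matched pairs of edges. It keeps the four disagreements, the ice rule and $\pi_v$. ∎

### 3.2. Free energy

*Proof of Lemma 2.4.* Define
$$S(s)=\lim_{\delta\downarrow0}\limsup_{m\to\infty}|\Lambda_m|^{-1}\log\max\{Z_m(\alpha):\alpha\text{ is }(s,\delta)\text{-flat}\}.$$
This is nonnegative and bounded in $s$. The upper bound in the lemma is immediate.

For the lower bound, let $\kappa=1-\|s\|_\infty$, fix $\varepsilon>0$ and put $\delta=\kappa\varepsilon/4$. Choose $m\ge4/(\kappa\varepsilon)$ and an $(s,\delta)$-flat $\alpha$ with $\log Z_m(\alpha)\ge(S(s)-\varepsilon)|\Lambda_m|$.

For large $n$, place disjoint translates of $\Lambda_m$ in $\Lambda_n$ so that they cover a fraction $1-O(\varepsilon)$ of it. Keep their rims at distance at least $\varepsilon m$ from each other, and at least $\varepsilon n$ from the rim of $\Lambda_n$. On each small rim put the heights of $\alpha$, with the constant chosen so that $|h-\ell_s|\le\delta m+1$. On the large rim put those of $\beta_n$, with $|h-\ell_s|=o(n)$.

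For $x,y$ on different small rims,
$$|h(x)-h(y)|\le(1-\kappa)\|x-y\|_1+2\delta m+2\le\|x-y\|_1 .$$
The same inequality holds between a small rim and the large one once $n$ is large. By Lemma 3.1 the prescribed heights extend. Each small box can then be refilled with any configuration having boundary arrows $\alpha$. As all weights are at least $1$, we get $\log Z_n(\beta_n)\ge(S(s)-O(\varepsilon))|\Lambda_n|$. ∎

*Proof of Lemma 2.5.* The product $Z_n(\alpha)Z_n(\alpha')$ is the total weight of the triples in $\Lambda_n$ with boundary arrows $(\alpha,\alpha')$. In such a triple, the strands match up the boundary edges $e_1,\dots,e_{2r}$ on which $\alpha\ne\alpha'$. We list these edges in cyclic order.

Join $e_{2j-1}$ to $e_{2j}$ by an auxiliary link for each $j$. Strands and links form closed cycles. Orient each cycle, and swap those strands whose direction disagrees with this orientation. Afterwards, one of $e_{2j-1},e_{2j}$ points into $\Lambda_n$ and the other points out.

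The rim heights of the new boundary conditions $\hat\alpha,\hat\alpha'$ thus differ by at most $2$, after a choice of constants. Also $\hat\alpha+\hat\alpha'=\beta_n+\beta_n'$. Hence both $\hat\alpha$ and $\hat\alpha'$ are $(\bar s,o(1))$-flat, uniformly in the triple.

This map preserves weights. It is injective for given $\alpha$, since $\alpha$ determines the direction of every strand that meets the boundary. There are only $e^{O(n)}$ pairs $(\hat\alpha,\hat\alpha')$, so Lemma 2.4 gives the bound.

Taking $(\alpha,\alpha')=(\beta_n,\beta_n')$ shows that $S$ is midpoint concave. Being bounded, it is concave. ∎

## 4. Technical issues

### 4.1. Facts from Gibbs measure theory

We use the following standard facts; see [8, Chapters 7 and 14].

- For a Gibbs measure, $\gamma_{\Lambda_n}(\cdot\mid\omega)$ converges a.s. to the conditional law $\nu$ given the tail.
- Conditioning a Gibbs measure on a tail event gives a Gibbs measure.
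- For an $\mathbb L$-invariant measure, invariant events agree a.s. with tail events, and $\nu$ commutes a.s. with the shifts in $\mathbb L$.
- Tail-trivial invariant measures are mixing.
- The ergodic components of an invariant Gibbs measure are Gibbs.

By Lemma 2.3, the conditional law of $\zeta$ given its outside in $\Lambda$ is $\hat\gamma_\Lambda$. Both $\Xi$ and the number $\mathcal N$ of infinite paths are functions of this outside. For $\mathcal N$, this holds because it equals the number of outgoing rays.

**Lemma 4.1.** *The tuple $(\Xi,\mathcal N,\omega_1,\omega_1')$ has the same law as $(\Xi,\mathcal N,\omega',\omega)$.*

*Proof.* Swapping all loops contained in $\Lambda_n$ is a weight-preserving bijection that fixes the outside. Letting $n\to\infty$, we see that swapping all loops preserves the law of $(\Xi,\mathcal N,\zeta)$. Swapping all loops and all infinite paths exchanges $\omega$ and $\omega'$. ∎

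We also record a consequence of Lemma 2.7, to be used once that lemma is proved. Every finite modification has positive probability under some $\hat\gamma_{\Lambda_n}$. Therefore:

> **(M)** If a property of $(\Xi,\zeta_p)$ holds a.s., then a.s. it holds for all finite modifications of $\zeta_p$, with $\Xi$ kept fixed.

### 4.2. Averages along paths

An *observable* is a bounded measurable function $g$ of $\Xi$, $\zeta_p$, the labels and a root edge $e$, which is invariant under simultaneous shifts in $\mathbb L$. It is *local* if it does not depend on the labels and depends on $\zeta_p$ only within a fixed distance of $e$.

Let $E_0$ be a set of representatives of the edges modulo $\mathbb L$, and put
$$\mathbb M(g)=\mathbb E\sum_{e\in E_0}g(e)\,\mathbf 1\{e\text{ lies on an infinite path}\}.$$

**Lemma 4.2.** *Almost surely, on each infinite path the averages of $g$ along the two rays converge to a common limit $\bar g$. If $u$ is an observable that is constant along paths, then $\mathbb M(gu)=\mathbb M(\bar gu)$.*

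*Proof.* Let $\theta e$ be the successor of $e$ on its path. The function $(e,e')\mapsto\mathbb E[g(e');\,e\text{ on an infinite path},\ \theta e=e']$ is invariant under simultaneous shifts. Summing it over $e\in E_0$ and all $e'$ thus gives the same result as summing over $e'\in E_0$ and all $e$. This says that $\mathbb M(g\circ\theta)=\mathbb M(g)$.

So $\theta$ is an invertible map preserving a finite measure. Apply Birkhoff's theorem to $\theta$ and $\theta^{-1}$. ∎

## 5. Proofs: Swapping infinite paths

### 5.1. The swapped triple is Gibbs

*Proof of Lemma 2.7.* Fix a box $D$, a bounded function $\varphi$, and a function $F$ of finitely many arrows and matchings. We must show that
$$\psi(\Xi,\zeta_p)=\varphi(\Xi)\,(F-\hat\gamma_DF)(\zeta_p)$$
has mean zero.

Let $D'$ be a box containing $D$ and everything on which $F$ and $\hat\gamma_DF$ depend. Choose $x_1,\dots,x_K\in\mathbb L$, with $K$ of order $n^2$, so that the boxes $D'+x_i$ are disjoint subsets of $\Lambda_n$. Let $Y=K^{-1}\sum_i\psi\circ\tau_{x_i}$. By stationarity, $\mathbb EY=\mathbb E\psi$.

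First fix $\Xi$ and sample a triple in $\Lambda_n$ with weight $W_{\Lambda_n}$ and arbitrary boundary conditions $(\alpha,\alpha')$. Given the outside of all the boxes $D+x_i$, the terms of $Y$ are independent, bounded and centred. By Hoeffding's inequality, $|Y|>\varepsilon$ has probability at most $2e^{-\lambda\varepsilon^2n^2}$, where $\lambda>0$ does not depend on $n$, $\Xi$ or the boundary conditions.

Now condition on the outside of $\zeta$ in $\Lambda_n$, with boundary arrows $(\beta,\beta')$. Inside $\Lambda_n$, the triple $\zeta_p$ arises from $\zeta$ by swapping some strands that run between boundary edges. Comparing boundary arrows with $\beta$ shows which strands were swapped. Thus the restriction of $\zeta_p$ determines that of $\zeta$, and both have the same weight.

Hence each value $\tilde\zeta$ of the restriction of $\zeta_p$ has conditional probability at most $W_{\Lambda_n}(\tilde\zeta)/(Z_n(\beta)Z_n(\beta'))$. The conditional probability of $|Y|>\varepsilon$ is therefore at most
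$$\sum_{\alpha+\alpha'=\beta+\beta'}\frac{Z_n(\alpha)Z_n(\alpha')}{Z_n(\beta)Z_n(\beta')}\;2e^{-\lambda\varepsilon^2n^2}.$$
The sum has $e^{O(n)}$ terms. By Lemmas 2.1 and 2.5 and optimality, the ratios are a.s. at most $e^{o(n^2)}$ along a subsequence. Along it, $Y\to0$ in probability. Since $Y$ is bounded, $\mathbb E\psi=0$. ∎

### 5.2. Reconnecting rays

In this subsection $0<p<1$.

**Lemma 5.1.** *Almost surely, $s(\omega_p)$ and $s(\omega_p')$ lie in $\mathcal S$.*

*Proof.* By symmetry it suffices to exclude the event $s_1(\omega_p)=1$. On this event, by stationarity, a.s. all horizontal arrows of $\omega_p$ point right. Then there are no loops, and each infinite path containing a horizontal edge has only one possible label. As the labels are independent and nondegenerate, there are a.s. only finitely many such paths.

Each of these paths uses at most one horizontal edge per column. So the horizontal disagreement edges have density zero, and $s_1(\omega_p')=1$. Since $\omega_p+\omega_p'=\omega+\omega'$, this gives $\bar s_1=1$, contrary to $\bar s\in\mathcal S$. ∎

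Call a box $R$ with at least three vertices on each side *good* if, in both $\omega_p$ and $\omega_p'$:

(i) the four corners of $R$ have type $\mathsf c$;

(ii) the height is not strictly monotone along any row or column of faces that crosses the interior of $R$ from rim to rim.

**Lemma 5.2.** *Almost surely, every finite set lies in the interior of a good box.*

*Proof.* Let $C$ be the set of vertices of type $\mathsf c$ in both configurations. We first show that $C$ has positive density.

By Lemmas 2.1 and 5.1, for large $n$ both height functions satisfy $|h(x)-h(0)|\le\|x\|_1-3$ on the rim of $\Lambda_n$. By Lemma 3.1 we can keep the rim heights and prescribe the heights $h(0),h(0)+1,h(0),h(0)+1$ around the origin. So some finite modification has $0\in C$. By stationarity, the event that $C$ is nonempty and has density zero is null. By (M), the density of $C$ is a.s. positive. Denote it by $2\delta$.

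Let $N=2n+1$ be large. Two applications of the Cauchy–Schwarz inequality give at least $\delta^4N^4$ quadruples $(i,i',j,j')$ with $\{i,i'\}\times\{j,j'\}\subset C\cap\Lambda_n$. Put $\eta=\delta^4/8$. At most $(\frac12\delta^4+o(1))N^4$ quadruples have $|i-i'|<\eta N$ or $|j-j'|<\eta N$. Hence $\Lambda_n$ contains a box with corners in $C$ and both sides at least $\eta N$. For large $n$ it satisfies (ii), by Lemmas 2.1 and 5.1.

Let $H_L$ be the event that $\Lambda_L$ lies in the interior of a good box, and let $\mathcal I$ be the invariant $\sigma$-algebra. We have shown that the shifts of $H_L$ occur with density at least $\eta^2$. The ergodic theorem gives $\mathbb P(H_L\mid\mathcal I)\ge\eta^2$ for every $L$. The decreasing intersection $\bigcap_LH_L$ is invariant and has positive conditional probability given $\mathcal I$. It therefore has probability one. ∎

*Proof of Lemma 2.8.* Choose a good box $R$ whose interior meets the paths of both rays. We first modify the arrows in $R$ so that its perimeter becomes a directed circuit of disagreement edges.

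Index the faces inside $R$ by $\{1,\dots,m\}\times\{1,\dots,n\}$, and let $h$ be the height function of $\omega_p$. On the outermost ring of these faces, set
$$g(i,1)=h(i,0)+1,\quad g(i,n)=h(i,n+1)+1,\quad g(1,j)=h(0,j)+1,\quad g(m,j)=h(m+1,j)+1.$$
Diagonally opposite faces at a vertex of type $\mathsf c$ have equal heights, so by (i) these prescriptions agree at the corners.

The function $g$ has increments $\pm1$ along the ring. It is therefore $1$-Lipschitz for pairs of faces on the same or adjacent sides. For the bottom and top sides, (ii) gives
$$|g(i,1)-g(i',n)|\le|h(i,0)-h(i,n+1)|+|i-i'|\le n-1+|i-i'|,$$
and the left and right sides are handled in the same way. By Lemma 3.1, $g$ extends to all faces inside $R$.

Use this extension inside $R$ and keep $h$ elsewhere. The perimeter is now a directed circuit. Do the same for $\omega_p'$ with $-1$ in place of $+1$, which directs the circuit the opposite way.

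Let $v$ be the first vertex of $R$ on the incoming ray, and $v'$ the last vertex of $R$ on the outgoing ray. Choose the matchings so that the incoming ray follows the perimeter from $v$ to $v'$ and continues into the outgoing ray. If $v=v'$, match the two rays directly. This uses one incoming and one outgoing edge at each vertex concerned, so the matchings in $R$ can be completed. ∎

### 5.3. Two or more infinite paths

**Lemma 5.3.** *Almost surely, for all distinct rays $\rho,\sigma$ of $\zeta$ and all $r$, the edges of $\rho$ within distance $r$ of $\sigma$ have asymptotic frequency zero along $\rho$.*

*Proof.* The assertion for a given pair of rays is unaffected by finite modifications and does not involve directions. We work with $\zeta_{1/2}$.

Let $g_L(e)=1$ if the path through $e$ has an edge within distance $r$ of $e$ that is at least $L$ steps away from $e$ along the path. Otherwise let $g_L(e)=0$. Then $g_L\downarrow0$ pointwise, so $\bar g_L\downarrow0$ a.s. by Lemma 4.2. This proves the assertion when $\rho$ and $\sigma$ belong to the same path.

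By Lemma 2.8 and (M), it then holds a.s. whenever one of the two rays is incoming and the other outgoing in $\zeta_{1/2}$. Given $\zeta$, two rays on distinct paths are in this position with probability $\frac12$. So the assertion holds a.s. for them as well. ∎

*Proof of Lemma 2.9.* Let $0<p<1$ and let $g$ be a local observable. Its average along a ray is unaffected by finite modifications. By Lemma 2.8, the incoming ray of any path can be joined to the outgoing ray of any other. Lemma 4.2 and (M) then show that a.s. $\bar g$ has the same value on all infinite paths.

Suppose that $\mathcal N\ge2$, and change the label of one path. We may compute the common value $\bar g$ along a different path. By Lemma 5.3 and locality, this value does not change. Since $0<p<1$, Kolmogorov's zero-one law shows that $\bar g$ is a.s. a function of $(\Xi,\zeta)$ alone.

Write $\xi$ for the label of the path through the root edge. By Lemma 4.2,
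$$\mathbb M\big(g\,(\xi-p)\,\mathbf 1_{\{\mathcal N\ge2\}}\big)=\mathbb M\big(\bar g\,(\xi-p)\,\mathbf 1_{\{\mathcal N\ge2\}}\big)=0. \tag{5.1}$$
By approximation in $L^1(\mathbb M)$, the left side vanishes for every observable $g$ that does not depend on the labels.

Let $f$ be a function of the arrows on a finite edge set $J$, and put $\varphi=\nu(f)-\nu'(f)$. The function
$$u(p)=\mathbb E\big[\varphi f(\omega_p);\,\mathcal N\ge2\big]$$
is a polynomial in $p$, because at most $|J|$ labels matter. Differentiating the Bernoulli weights gives
$$p(1-p)u'(p)=\sum_{e\in J}\mathbb E\Big[\frac{\varphi f(\omega_p)}{n_e}\,(\xi_e-p);\ \mathcal N\ge2,\ e\text{ on an infinite path}\Big].$$
Here $\xi_e$ is the label of the path through $e$, and $n_e$ is the number of edges of $J$ on that path. Each term vanishes by (5.1). Hence $u(0)=u(1)$.

On $\{\mathcal N=0\}$ we have $\omega_1=\omega$. Together with Lemma 4.1, this gives
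$$\mathbb E\big[\varphi\,(f(\omega)-f(\omega'));\ \mathcal N\ne1\big]=0 .$$
Condition on the outside of $\Lambda_n$ and let $n\to\infty$. We obtain $\mathbb E[\varphi^2;\,\mathcal N\ne1]=0$. Letting $f$ run through the indicators of cylinder sets proves the lemma. ∎

## 6. Proofs: A single path and the classification

In Sections 6.1–6.3 we assume, for a contradiction, that $\nu\ne\nu'$ a.s. By Lemma 2.9 there is then a.s. exactly one infinite path, which we call $\wp$.

The plan is to swap only the segment of $\wp$ between two given edges. Each configuration alone reveals where the swap took place. The two configurations remain essentially independent, which forces the location of the segment to be essentially deterministic. This will be incompatible with translation invariance.

### 6.1. Detecting a swap

**Lemma 6.1.** *For each $\varepsilon>0$ there is a measurable function $T(\eta,\kappa)\in\{0,1\}$ of a configuration $\eta$ and a measure $\kappa$, depending on finitely many arrows of $\eta$, such that with probability at least $1-\varepsilon$,*
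$$T(\omega,\nu)=T(\omega',\nu')=0\qquad\text{and}\qquad T(\omega_1,\nu)=T(\omega_1',\nu')=1. \tag{6.1}$$

*Proof.* Let $f_1,f_2,\dots$ be the indicators of the cylinder sets, and let $F=(2^{-j}f_j)_j$, with values in $\ell^2$. Put $m_x(\kappa)=\kappa(F\circ\tau_x)$. Writing $\operatorname{Av}$ for the average over $x\in\mathbb L\cap\Lambda_r$, define
$$U_r(\eta,\kappa)=\big\|\operatorname{Av}\big(m_x(\kappa)-F(\tau_x\eta)\big)\big\|+\big|\operatorname{Av}\big\langle m_x(\kappa)-F(\tau_x\eta),\,m_x(\kappa)\big\rangle\big| .$$
Set $m=m_0(\nu)$ and $m'=m_0(\nu')$. Since $\mu$ is ergodic and $m$ is the conditional mean of $F(\omega)$ given the tail, $U_r(\omega,\nu)\to0$ a.s.

Let $\mathcal I$ be the invariant $\sigma$-algebra of the pair $(\omega,\omega')$. Up to null sets it lies in the tail of the pair. Given that tail, $F(\omega')$ has mean $m'$. Hence, a.s.,
$$U_r(\omega',\nu)\to\|\mu(F)-\mu'(F)\|+\big|\mathbb E[\langle m-m',m\rangle\mid\mathcal I]\big| .$$
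If $\mu\ne\mu'$, the first term is positive. If $\mu=\mu'$, ergodicity gives $\mathbb E[\|m\|^2\mid\mathcal I]=\mathbb E[\|m'\|^2\mid\mathcal I]$. The second term then equals $\frac12\mathbb E[\|m-m'\|^2\mid\mathcal I]$, which is a.s. positive because $m\ne m'$ a.s.

By Lemma 4.1, $U_r(\omega_1,\nu)$ also has an a.s. positive limit. The same arguments apply with the two samples exchanged. Choose $t>0$ small and then $r$ large, so that with probability at least $1-\varepsilon$,
$$U_r(\omega,\nu),\ U_r(\omega',\nu')<t\qquad\text{and}\qquad U_r(\omega_1,\nu),\ U_r(\omega_1',\nu')>3t.$$
Truncate $F$ to finitely many coordinates, so that $U_r$ changes by less than $t$ uniformly. Let $T$ be the indicator that the truncated quantity exceeds $2t$. ∎

### 6.2. Swapping a segment

Fix distinct edges $e,e'$. Let $G$ be the event that $e$ is a disagreement edge and that following the matchings from $e$ leads to $e'$. On $G$, the *segment* is the strand from the midpoint of $e$ to the midpoint of $e'$.

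Let $(\omega^*,\omega'^*,\pi)$ be the result of swapping the segment. In $\omega^*$, both halves of $e$ point towards its midpoint, and both halves of $e'$ point away from its midpoint. We call these a *sink* and a *source*. In $\omega'^*$ the roles are reversed. The ice rule still holds at all vertices.

**Lemma 6.2.** *If $\mathbb P(G)>0$, there are finite measures $Q,Q'$ such that, for all measurable $\Phi\ge0$,*
$$(Q\otimes Q')(\Phi)\ \le\ \mathbb E\big[\Phi\big((\omega^*,\nu),(\omega'^*,\nu')\big);\,G\big]\ \le\ 2\,(Q\otimes Q')(\Phi). \tag{6.2}$$

*Proof.* For a box $\Lambda$ having $e,e'$ as inner edges, define a finite measure by
$$Q_\Lambda(\Psi)=\int\mu(d\omega)\,\frac1{Z_\Lambda(\omega)}\sum_\eta w_\Lambda(\eta)\,\Psi(\eta,\nu(\omega)).$$
The sum runs over the configurations $\eta$ with a sink at $e$ and a source at $e'$ that agree with $\omega$ off the inner edges of $\Lambda$.

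Let $\Lambda\subset\Lambda'$. Apply $\mu=\mu\gamma_{\Lambda'}$ and sum over the inner edges of $\Lambda$. This shows that $Q_\Lambda$ is the restriction of $Q_{\Lambda'}$ to those $\eta$ with $Z_\Lambda(\eta)>0$. Hence $Q_{\Lambda_n}$ increases to a measure $Q$.

Define $Q'_\Lambda$ and $Q'$ from $\mu'$ in the same way, with source and sink exchanged. Let $\hat Q_\Lambda$ be $Q_\Lambda\otimes Q'_\Lambda$, supplemented by independent matchings chosen with probabilities proportional to $W_v$. Let $\hat Q$ be the increasing limit of $\hat Q_{\Lambda_n}$.

By Lemma 2.3, swapping the segment is a weight-preserving bijection between the following two sets, for any given outside:

- the triples in $G$ whose segment lies in $\Lambda$;
- the triples with these sources and sinks, together with a marked strand in $\Lambda$ from $e'$ to $e$.

Sum over this bijection and let $\Lambda\uparrow\mathbb Z^2$. By monotone convergence, the middle term of (6.2) equals $\hat Q(N\Phi)$, where $N$ is the number of strands from $e'$ to $e$.

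Two strands start at the midpoint of $e'$, so $N\le2$. Each of them either ends at the midpoint of $e$ or is an outgoing ray. Under $\hat Q_\Lambda$, the law of the outside of $\Lambda$ is absolutely continuous with respect to its law under $\mathbb P$. So there is only one outgoing ray, and $N\ge1$ holds $\hat Q$-a.e.

Taking $\Phi=1$ shows that the product of the total masses of $Q$ and $Q'$ is positive and finite. Both measures are therefore finite, and (6.2) follows. ∎

### 6.3. Exclusion of a single path

*Proof of Lemma 2.10.* Since $\wp$ exists a.s., some edge $e_0$ has $\vartheta=\mathbb P(e_0\in\wp)>0$. Fix $\varepsilon>0$, put $\delta=7\varepsilon$, and take $T$ from Lemma 6.1. For $z\in\mathbb L$, write $T_z(\eta,\kappa)=T(\tau_z\eta,\tau_z\kappa)$.

Let $D$ be a box whose inner edges include $e_0$ and all edges read by $T_z$, for $z=0$ and for the four neighbours of $0$ in $\mathbb L$. The piece of $\wp$ between its first and last visits to $D$ is finite or empty. Choose $L$ so that $D\subset\Lambda_L$ and this piece lies in $\Lambda_L$ with probability at least $1-\varepsilon$.

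Take $e=e_0+x$ and $e'=e_0+y$ with $x,y\in\mathbb L$. Call $z\in\mathbb L$ *admissible* if neither $e$ nor $e'$ meets $z+\Lambda_L$. If $|x-y|$ is large enough, two things hold. First, $e$ and $e'$ lie on a common loop with probability at most $\varepsilon$. Second, the admissible points form a connected subset of $\mathbb L$, since they are the complement of two distant rectangles.

Let $G_z$ be the event that $G$ occurs and the segment meets $z+D$. We claim that
$$\mathbb P(G_z)\le8\delta\qquad\text{for all admissible }z. \tag{6.3}$$

Fix an admissible $z$. Outside an event of probability at most $\delta$, all of the following hold:

- $e$ and $e'$ are not on a common loop;
- the shift of (6.1) holds at $z$ and at its four neighbours;
- the piece of $\wp$ between its first and last visits to $z+D$ lies in $z+\Lambda_L$.

If $G$ also occurs, then the segment is part of $\wp$, and it contains either all or none of that piece. In $z+D$, the pair $(\omega^*,\omega'^*)$ then agrees with $(\omega_1,\omega_1')$ or with $(\omega,\omega')$, respectively. So on $G$, outside an event of probability at most $\delta$, we have for every neighbour $z'$ of $z$
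$$T_z(\omega^*,\nu)=T_z(\omega'^*,\nu')=T_{z'}(\omega^*,\nu)=\mathbf 1_{G_z}. \tag{6.4}$$

We may assume that $\mathbb P(G)>8\delta$, since otherwise (6.3) is trivial. By (6.2), the total mass $M$ of $Q\otimes Q'$ exceeds $4\delta$. Let $u(z)$ and $u'(z)$ be the probabilities of $\{T_z=1\}$ under the normalizations of $Q$ and $Q'$. From (6.2), (6.4) and the product structure, we get
$$\min\{u(z),1-u(z)\}\le u(z)(1-u'(z))+u'(z)(1-u(z))\le\delta/M, \tag{6.5}$$
$$|u(z)-u(z')|\le\delta/M, \tag{6.6}$$
$$Mu(z)\le\delta+\mathbb P(G_z)\qquad\text{and}\qquad\mathbb P(G_z)\le\delta+2Mu(z). \tag{6.7}$$

Recall that $\delta/M<\frac14$. By (6.5), at each admissible $z$ either $u(z)\le\delta/M$ or $u(z)\ge1-\delta/M$. By (6.6) and connectedness, the same alternative holds at all admissible points.

The segment is finite, so $\mathbb P(G_z)\to0$ as $z\to\infty$. The first inequality in (6.7) thus selects the alternative $u\le\delta/M$. The second inequality then gives $\mathbb P(G_z)\le3\delta$, which proves (6.3).

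Now let $x,y,z\in\mathbb L$ be pairwise far apart. If $e_0+x$, $e_0+y$ and $e_0+z$ all lie on $\wp$, then one of them lies on the segment between the other two. Summing (6.3) over the six possible orders gives
$$\mathbb P(e_0+x,\ e_0+y,\ e_0+z\in\wp)\le48\delta .$$
Average this over $x,y,z\in\mathbb L\cap\Lambda_n$ and let $n\to\infty$. By Jensen's inequality the average of the left side is at least $\vartheta^3$. Hence $\vartheta^3\le336\,\varepsilon$, which is false for small $\varepsilon$. ∎

### 6.4. Classification of Gibbs measures

**Lemma 6.3.** *If $\mu,\mu'$ form an optimal pair, then $\mu=\mu'$, and this measure has a trivial tail.*

*Proof.* The variables $\nu$ and $\nu'$ are independent. By Lemma 2.10, their laws have a common atom. Both laws are $\mathbb L$-invariant, so the orbit of this atom is finite. By ergodicity, both laws are uniform on the orbit. Averaging gives $\mu=\mu'$. In particular, the flow of $\mu$ is $\bar s\in\mathcal S$.

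Each measure $\kappa$ in the orbit equals $\mu(\cdot\mid\nu=\kappa)$. It is therefore a tail-trivial Gibbs measure with flow $\bar s$. All these measures are invariant, and hence ergodic, under some smaller lattice $k'\mathbb Z^2$. Any two of them form an optimal pair for that lattice, so they coincide by the first paragraph. Thus $\nu$ is a.s. constant. ∎

*Proof of Theorem 2.11.* **Uniqueness and (b).** These follow from Lemma 6.3 and the observation after Definition 2.6. A tail-trivial $\mathbb Z^2$-invariant measure is ergodic under every $k\mathbb Z^2$, which gives the second statement in (a).

**Existence and (c).** Let $\mu$ be a limit point of the averages in (c). It is a $\mathbb Z^2$-invariant Gibbs measure. The sum of the horizontal arrows in $\Lambda_N$ is determined by the rim heights, and so is the sum of the vertical arrows. Hence $\int s(\omega)\,d\mu=s$. It suffices to show that $s(\omega)=s$ a.s., for then all ergodic components of $\mu$ have flow $s$.

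Cover $\Lambda_N$ by a grid of translates $B_i$ of $\Lambda_n$, keeping those contained in $\Lambda_N$. Let $X$ be the collection of arrows on the inner edges of $\Lambda_N$ that are not inner to any $B_i$. Under $\gamma_{\Lambda_N}(\cdot\mid\eta_N)$, the probability of a value of $X$ is $\prod_iZ_{B_i}/Z_N(\eta_N)$ times the weight of the uncovered vertices. The entropy of $X$ is $O(N^2/n+nN)$. Taking logarithms and expectations gives
$$\log Z_N(\eta_N)\le\sum_iE\log Z_{B_i}+O(N^2/n+nN).$$
Average over the position of the grid and let $N\to\infty$. By Lemma 2.4,
$$|\Lambda_n|^{-1}\int\log Z_n(\omega)\,d\mu\ \ge\ S(s)-O(1/n). \tag{6.8}$$

Let $A$ be an affine function with $A\ge S$ on $\mathcal S$ and $A(s)=S(s)$. Apply Lemma 2.5 to the boundary arrows of $\omega$ and a sequence with flow $s$. This gives, a.s.,
$$\limsup_{n\to\infty}|\Lambda_n|^{-1}\log Z_n(\omega)\le2S\big(\tfrac12(s(\omega)+s)\big)-S(s)\le A(s(\omega)).$$
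The right side has mean $S(s)$. By (6.8) and boundedness, $|\Lambda_n|^{-1}\log Z_n(\omega)\to A(s(\omega))$ in $L^1(\mu)$, and so a.s. along a subsequence.

Since $A\ge S$, Lemma 2.5 now shows that almost every pair of ergodic components whose flows have their midpoint in $\mathcal S$ is optimal. By Lemma 6.3, such components coincide.

The set of pairs of distinct flows with midpoint in $\mathcal S$ is open. So no two distinct points in the support of the law of $s(\omega)$ have their midpoint in $\mathcal S$. The support is then either a single point of $\mathcal S$, or a set of boundary points any two of which share a side of the square. In the second case it lies in a single side, which is impossible because its mean is $s\in\mathcal S$. Hence $s(\omega)=s$ a.s.

**Strict convexity.** Suppose that $S$ is affine on a segment with distinct endpoints $s,s'\in\mathcal S$. By Lemmas 2.1 and 2.4, the measures $\mu_s$ and $\mu_{s'}$ form an optimal pair. Lemma 6.3 then gives $\mu_s=\mu_{s'}$, which is false.

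**Part (d).** We combine Leonov's coboundary argument [13] with the height offset idea of [20]. The centred variables $D_x=h(x)-h(0)-\ell_s(x)$ satisfy
$$D_x\circ\tau_y-D_x=D_y\circ\tau_x-D_y .$$
Suppose that $D_{x_j}$ is bounded in $L^2(\mu_s)$ for some sequence $x_j\to\infty$. Passing to a subsequence, let $\psi$ be its weak limit.

By (b), $\mu_s$ is mixing, so $D_y\circ\tau_{x_j}\to0$ weakly. Thus $\psi\circ\tau_y-\psi=-D_y$. For $y=(1,0)$ we have $D_y=\pm1-s_2$, and so
$$e^{i\pi\psi}\circ\tau_y=-e^{i\pi s_2}\,e^{i\pi\psi}.$$
Since $|s_2|<1$, the eigenvalue $-e^{i\pi s_2}$ differs from $1$. This contradicts mixing. ∎

## References

[1] A. Aggarwal. Nonexistence and uniqueness for pure states of ferroelectric six-vertex models. *Proc. Lond. Math. Soc.* **124** (2022).

[2] M. Biskup and T. Richthammer. Gibbs measures on permutations over one-dimensional discrete point sets. *Ann. Appl. Probab.* **25** (2015), 898–929.

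[3] J.-Y. Cai, T. Liu and P. Lu. Approximability of the six-vertex model. *Proc. ACM–SIAM Symposium on Discrete Algorithms* (2019).

[4] N. Chandgotia, S. Sheffield and C. Wolfram. Large deviations for the 3D dimer model. arXiv:2304.08468.

[5] H. Duminil-Copin, A. Karrila, I. Manolescu and M. Oulamara. Delocalization of the height function of the six-vertex model. *J. Eur. Math. Soc.* **26** (2024).

[6] H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu and T. Tikhonovskaia. On the six-vertex model's free energy. *Comm. Math. Phys.* **395** (2022).

[7] D. van Engelenburg and M. Lis. An elementary proof of phase transition in the planar XY model. *Comm. Math. Phys.* **399** (2023). arXiv:2110.09465.

[8] H.-O. Georgii. *Gibbs Measures and Phase Transitions*, 2nd ed. De Gruyter, 2011.

[9] A. Glazman and P. Lammers. Delocalisation and continuity in 2D: loop O(2), six-vertex, and random-cluster models. *Comm. Math. Phys.* **406** (2025).

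[10] R. Kenyon, A. Okounkov and S. Sheffield. Dimers and amoebae. *Ann. of Math.* **163** (2006).

[11] P. Lammers and M. Tassy. Macroscopic behavior of Lipschitz random surfaces. *Probab. Math. Phys.* **5** (2024).

[12] O. E. Lanford and D. Ruelle. Observables at infinity and states with short range correlations in statistical mechanics. *Comm. Math. Phys.* **13** (1969).

[13] V. P. Leonov. On the dispersion of time-dependent means of a stationary stochastic process. *Theory Probab. Appl.* **6** (1961).

[14] E. H. Lieb. Residual entropy of square ice. *Phys. Rev.* **162** (1967).

[15] R. Lyons and O. Schramm. Indistinguishability of percolation clusters. *Ann. Probab.* **27** (1999).

[16] C. McQuillan. Approximating Holant problems by winding. arXiv:1301.2880.

[17] A. Raoufi. Translation-invariant Gibbs states of the Ising model: general setting. *Ann. Probab.* **48** (2020). arXiv:1710.07608.

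[18] N. Reshetikhin. Lectures on the integrability of the six-vertex model. arXiv:1010.5031.

[19] K. Ryan. The spin-1/2 Heisenberg XXZ chain and the Lorentz mirror model with loop weight 2. arXiv:2608.21306.

[20] S. Sheffield. Random surfaces. *Astérisque* **304** (2005).

[21] B. Sutherland, C. N. Yang and C. P. Yang. Exact solution of a model of two-dimensional ferroelectrics in an arbitrary external electric field. *Phys. Rev. Lett.* **19** (1967).
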